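# Drinfeld cusp forms of arbitrary rank: dimensions, residues and generators

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every coefficient ring, every rank $r$ and every fine congruence subgroup, we prove that the Drinfeld cusp forms are a free module, generated in weight $r$, over a polynomial ring in $r$ forms of weight one. We deduce exact dimension formulas in all weights, as predicted by Pink. We extend Teitelbaum's isomorphism between cusp forms and harmonic cocycles to all ranks, weights, types and levels. Over $\mathbb F_q[T]$ we show that the ring of modular forms of any principal level is generated by Eisenstein series of weight one. The main tool is an explicit reproducing kernel.

## 1. Introduction

Let $K$ be a global function field with constant field $\mathbb F_q$ of characteristic $p$. Fix a place $\infty$ with uniformizer $\pi$. Let $A$ be the ring of functions regular away from $\infty$, with zeta function $\zeta_A$, and let $C$ be the completed algebraic closure of $K_\infty$.

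Let $V$ be a $K$-vector space of dimension $r\ge2$ and $Y\subset V$ an $A$-lattice. The letter $\mathfrak n$ denotes a nonzero proper ideal, and $\Gamma(\mathfrak n)=\ker(\mathrm{GL}(Y)\to \mathrm{GL}(Y/\mathfrak nY))$. A *congruence subgroup* is a group $\Gamma$ between some $\Gamma(\mathfrak n)$ and $\mathrm{GL}(Y)$. Following Pink, it is *fine* if its image in $\mathrm{GL}(Y/\mathfrak pY)$ is a $p$-group for some maximal ideal $\mathfrak p$. Every $\Gamma(\mathfrak n)$ is fine. A fine group lies in $\mathrm{SL}(Y)$, and its finite subgroups are $p$-groups.

Write $M(\Gamma)=\bigoplus M_k(\Gamma)$ and $S(\Gamma)=\bigoplus S_k(\Gamma)$ for the modular forms and cusp forms, and $S_{k,m}(\Gamma)$ for the cusp forms of type $m$. For fine $\Gamma$, let $X_\Gamma=\operatorname{Proj}M(\Gamma)$ be the Satake compactification and $\mathcal L$ its line bundle of forms of weight one. For a subspace $0\ne U\subset V$, put $Y_U=Y\cap U$, and let $\Gamma_U\subset\mathrm{GL}(Y_U)$ be the image of the stabilizer of $U$. It is fine if $\Gamma$ is.

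### Previous results

*Dimensions.* In rank two, dimension formulas come from Riemann–Roch [G86]. In higher rank they were known for $A=\mathbb F_q[T]$ and certain groups of level $1$ or $T$ [PS, P13, BBP], and for cusp forms of level $T^n$ [P21]. Pink [P21, Introduction] predicted that every fine $\Gamma\subset \mathrm{SL}_r(A)$ satisfies
$$\dim S_k(\Gamma)=c(A,r)\,[\mathrm{SL}_r(A):\Gamma]\binom{k-1}{r-1}$$
for some constant $c(A,r)$. He also predicted freeness over group rings, and asked for $\dim M_k(\Gamma)$.

*Residues.* Teitelbaum [Te] identified cusp forms of rank two with harmonic cocycles. Gräf [Gr] constructed a residue map in rank three and, conditionally, a right inverse. Its bijectivity on cusp forms is conjectured; see [BGK]. Böckle and Chinthalagiri Venkata [BC] determined the homotopy type of the unstable part of the building for $\Gamma(\mathfrak n)$.

*Generators.* Gekeler [G4, G7] defined a subring $\mathbf{Eis}(\mathfrak n)\subset M(\Gamma(\mathfrak n))$ generated by Eisenstein series, and proved that $M(\Gamma(\mathfrak n))$ is its normalization. He asked whether the Eisenstein compactification $\operatorname{Proj}\mathbf{Eis}(\mathfrak n)$ is normal and, over $\mathbb F_q[T]$, whether the two rings agree. They do when $\deg\mathfrak n=1$ [PS], and $\mathbf{Eis}(T^n)$ contains the cusp forms [P21]. In rank two, Cornelissen [Co] proved generation by Eisenstein series of weight one together with cusp forms of weight two.

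### New results

For fine $\Gamma$ put
$$d(\Gamma)=[\mathrm{SL}(Y):\Gamma]\prod_{i=1}^{r-1}|\zeta_A(-i)|.$$
In rank one this number is $1$.

**Theorem A.** *Let $\Gamma$ be fine and $k\ge1$.*

1. *There exist $f_1,\dots,f_r\in M_1(\Gamma)$ without a common zero on $X_\Gamma$. For any such forms, multiplication is an isomorphism*
$$C[f_1,\dots,f_r]\otimes_C S_r(\Gamma)\xrightarrow{\ \sim\ }S(\Gamma).$$
2. *With $U$ running through the $\Gamma$-orbits of nonzero subspaces of $V$,*
$$\dim S_k(\Gamma)=d(\Gamma)\binom{k-1}{r-1},\qquad \dim M_k(\Gamma)=\sum_U d(\Gamma_U)\binom{k-1}{\dim U-1}.$$
3. *The ring $M(\Gamma)$ is generated in weights at most $r$, and $H^i(X_\Gamma,\mathcal L^k)=0$ for $i>0$.*
4. *If $\Gamma$ is normal in a fine group $\Gamma'$, then $S_k(\Gamma)$ is free over $C[\Gamma'/\Gamma]$.*

Let $\mathcal B$ be the Bruhat–Tits building of $\mathrm{PGL}(V_\infty)$, where $V_\infty=V\otimes K_\infty$. Let $\mathrm{Har}(W)$ be the group of *harmonic cocycles* with values in $W$, that is, the possibly infinite simplicial $(r-1)$-cycles on $\mathcal B$ with coefficients in $W$. Let $\mathrm{St}$ be the Steinberg module of $V$. For $k\ge r$ put
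$$W_k=\operatorname{Hom}_K(\operatorname{Sym}^{k-r}V\otimes\textstyle\bigwedge^rV,\ C).$$

**Theorem B.** *For every congruence subgroup $\Gamma$, every $k\ge r$ and every $m$, the residue map is a Hecke-equivariant isomorphism*
$$\operatorname{Res}:S_{k,m}(\Gamma)\xrightarrow{\ \sim\ }\mathrm{Har}(W_k\otimes{\det}^m)^\Gamma .$$
*If $\Gamma$ is fine, Poincaré series give an isomorphism $(\mathrm{St}\otimes W_k)_\Gamma\cong S_k(\Gamma)$.*

**Theorem C.**

1. *If $A=\mathbb F_q[T]$, then $M(\Gamma(\mathfrak n))$ is generated by Eisenstein series of weight one. Hence it equals $\mathbf{Eis}(\mathfrak n)$, and the Eisenstein compactification is projectively normal and equals the Satake compactification.*
2. *If $A=\mathbb F_q[T]$, $Y=A^r$, and $\mathrm{St}_q$ is the Steinberg module of $\mathbb F_q^r$, then for $k\ge r$*
$$S_k(\Gamma(\mathfrak n))\cong\operatorname{Ind}_{\mathrm{GL}_r(\mathbb F_q)}^{\mathrm{GL}_r(A)/\Gamma(\mathfrak n)}(\mathrm{St}_q\otimes W_k).$$
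3. *If $\operatorname{Pic}A\ne0$, then $\operatorname{Proj}\mathbf{Eis}(\mathfrak n)$ is not normal.*

The normality question for $\Gamma(\mathfrak n)$ thus remains open only for the finitely many non-polynomial rings $A$ of class number one.

The central step is in §3. We average a Bezoutian determinant of Eisenstein series over $\Gamma$, and the result reproduces all cusp forms under a trace pairing. Bezoutians play this role for complete intersections [SS]. Theorem A(1) says that $S(\Gamma)$ is an Ulrich module; an analogue for finite hyperplane arrangements is due to Kummer and Vinzant [KV]. Related Poincaré series in rank two appear in [Ku, BP].

## 2. Foundations and Poincaré series

Let $\Psi_U$ be the space of $K_\infty$-linear injections $x:U_\infty\to C$. Put $\Psi=\Psi_V$ and $\overline\Psi=\bigsqcup_{U\ne0}\Psi_U$. We view $v\in V$ as the linear function $v(x)=x(v)$. The group $\mathrm{GL}(V)$ acts freely on $\Psi$, and acts on functions by $(\gamma F)(x)=F(x\circ\gamma)$.

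In the strong topology on $\overline\Psi$, a sequence $x_n\in\Psi_{U'}$ tends to $x\in\Psi_U$, where $U\subset U'$, if $x_n|_U\to x$ and $|v(x_n)|\to\infty$ uniformly for $v\in Y_{U'}\setminus U$. This does not depend on the lattice.

A modular form of weight $k$ and type $m$ is a holomorphic function on $\Psi$ that extends continuously to $\overline\Psi$ and satisfies
$$F(cx)=c^{-k}F(x),\qquad \gamma F=(\det\gamma)^{-m}F\quad(\gamma\in\Gamma).$$
It is a cusp form if it vanishes outside $\Psi$. In rank one, a fine group is trivial, $M=C[1/v]$, and we let $S$ be the ideal $(1/v)$.

We use the following known facts, for fine $\Gamma$.

**(F1)** [P13; BBP, Part II] The ring $M(\Gamma)$ is a finitely generated normal domain of dimension $r$. The bundle $\mathcal L$ is ample and $M_k(\Gamma)=H^0(X_\Gamma,\mathcal L^k)$. The quotient $\Gamma\backslash\Psi$ is the analytification of a smooth dense open subset $Z^\circ$ of $Z=\operatorname{Spec}M(\Gamma)$.

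**(F2)** [Ha; G7, §§1, 4, 5] Evaluation identifies $\Gamma\backslash\overline\Psi$ with $Z(C)\setminus\{0\}$. There are finitely many $\Gamma$-orbits of subspaces $U$, and their strata are locally closed of dimension $\dim U$. Restriction to $\Psi_U$ maps $M(\Gamma)$ to $M(\Gamma_U)$.

**(F3)** [BBP, §§4, 9] Let $U$ be a hyperplane, and $e_1,\dots,e_r$ a basis of $V$ with $e_2,\dots,e_r\in U$. Let $\Lambda$ consist of those $\lambda\in U$ for which $\Gamma$ contains the map fixing $U$ pointwise and sending $e_1$ to $e_1+\lambda$. Put $t=\sum_{\lambda\in\Lambda}(e_1+\lambda)^{-1}$. Then $(t,e_2,\dots,e_r)$ are étale local coordinates on $Z$ along the stratum of $U$, which is given by $t=0$.

**(F4)** [G7, §10.1 and Corollary 10.4] For nonconstant $a\in A$, the discriminant $\Delta_a$ has weight $|a|^r-1$ and no zero on $\Psi$. Let $\Gamma=\Gamma(\mathfrak n)$, and let $U$ be a hyperplane with $Y/Y_U\cong\mathfrak a$. The order of $\Delta_a$ in $t$ is
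$$(q-1)|\mathfrak n|^{r-1}(1-|a|^r)\,\zeta_{(\mathfrak a^{-1})}(1-r).$$
Here $|\mathfrak n|=\#(A/\mathfrak n)$, $|a|=\#(A/aA)$, and $\zeta_{(\mathfrak b)}$ is the partial zeta function of an ideal class.

For a discrete subgroup $\Lambda\subset C$ one has $\sum_{\lambda\in\Lambda}(z+\lambda)^{-1}=1/\exp_\Lambda(z)$ and $\exp_\Lambda'=1$. So these sums never vanish, and in (F3) we have $\partial t/\partial e_1=-t^2$.

### Series

Let $c$ be a bounded $\Gamma$-invariant function on $(V\setminus0)^k$, supported on tuples from some lattice. Define
$$E[c]=\sum_{\mathbf v}\frac{c(\mathbf v)}{v_1\cdots v_k}.$$
Fix a norm on $V_\infty$. On each affinoid of $\Psi$ we have $|v(x)|\ge\varepsilon\|v\|$ for some $\varepsilon>0$, so the series converges uniformly there. As $x$ approaches $\Psi_U$, the terms with some $v_i\notin U$ tend uniformly to zero. Thus $E[c]\in M_k(\Gamma)$, and its restriction to $\Psi_U$ is the subseries over $U^k$.

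The *Poincaré series* $P_{\mathbf v}$ is $E[c]$ for the indicator function $c$ of the orbit $\Gamma\mathbf v$. Suppose $\mathbf v$ spans $U$, and let $\Gamma^U$ be the pointwise stabilizer of $U$. Then
$$P_{\mathbf v}=\sum_{\gamma\in\Gamma/\Gamma^U}\gamma\Big(\frac1{v_1\cdots v_k}\Big).\tag{2.1}$$
This form vanishes on $\Psi_{U'}$ unless $U'$ contains a $\Gamma$-translate of $U$. Its restriction to $\Psi_U$ is the Poincaré series of $\mathbf v$ for $\Gamma_U$.

Let $\mathcal P_k\subset S_k(\Gamma)$ be the span of the $P_{\mathbf v}$ for which $\mathbf v$ spans $V$. A finite-dimensional space of functions is closed under pointwise limits. So $E[c]\in\mathcal P_k$ whenever $c$ is supported on spanning tuples. In particular,
$$E[c]\cdot\mathcal P_k\subset\mathcal P_{k+1}\quad\text{for every series }E[c]\text{ of weight one.}\tag{2.2}$$

**Lemma 2.1.** *For fine $\Gamma$, the series $E[c]$ of weight one have no common zero on $\overline\Psi$.*

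*Proof.* The group acts on $N=\mathfrak p^{-1}Y/Y$ through a $p$-group. So there is a complete $\mathbb F_q$-flag $(N_i)$, with $N_i=N_{i-1}\oplus\mathbb F_qu_i$, such that each coset $u_i+N_{i-1}$ is $\Gamma$-stable. Let $c_i$ be the indicator function of its preimage in $\mathfrak p^{-1}Y$.

Given $U$, take the least $i$ for which $N_i$ meets $\mathfrak p^{-1}Y_U/Y_U$ nontrivially. The support of $c_i$ meets $U$ in exactly one coset of $Y_U$. Hence $E[c_i]$ has no zero on $\Psi_U$. ∎

A *parameter system* is a tuple $f=(f_1,\dots,f_r)$ in $M_1(\Gamma)$ with no common zero on $X_\Gamma$. Since $\dim X_\Gamma=r-1$, general linear combinations of the series in Lemma 2.1 form one. A parameter system defines a finite map $f:Z\to\mathbb A^r$ of degree
$$\delta(\Gamma):=(\mathcal L^{r-1}).$$
Since $\Gamma$ acts freely on $\Psi$, we have $\delta(\Gamma')=[\Gamma:\Gamma']\,\delta(\Gamma)$ for congruence subgroups $\Gamma'\subset\Gamma$.

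Call a fine group *small* if it has a parameter system $f_i=E[c_i]$ whose Jacobian determinant on $\Psi$ is not identically zero.

**Lemma 2.2.** *Every congruence subgroup contains a small $\Gamma(\mathfrak n)$.*

*Proof.* Choose a basis $v_1,\dots,v_r$ of $V$ in $Y$. Take $\mathfrak n=a^j\mathfrak n_0$, where $a$ is nonconstant and $\Gamma(\mathfrak n_0)\subset\Gamma$. As $j\to\infty$, the series $\sum_{w\in v_i+\mathfrak nY}1/w$ tend to $1/v_i$, together with their first derivatives. So their Jacobian is nonzero for large $j$. Now take general linear combinations of these series and those of Lemma 2.1. ∎

We also need a standard partial fraction expansion (compare [BV]).

**Lemma 2.3.** *If nonzero vectors $w_1,\dots,w_k$ span $V$, then $1/(w_1\cdots w_k)$ is a $K$-linear combination of functions $v_1^{-m_1}\cdots v_r^{-m_r}$, where $\mathbf v$ is a basis, $m_i\ge1$ and $\sum m_i=k$.*

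*Proof.* Consider a term $\prod w_j^{-m_j}$ whose support spans $V$. If the support is dependent, choose a relation $w_i=\sum_{j>i}a_jw_j$ within it, and multiply the term by $1=\sum a_jw_j/w_i$. Each resulting term has the same degree, spanning support, and a lexicographically larger exponent vector. So the process terminates. ∎

## 3. The reproducing kernel

**Proposition 3.1.** *Let $\Gamma$ be small, with $f_i=E[c_i]$ as in the definition. Then $C[f]\otimes S_r(\Gamma)\to S(\Gamma)$ is an isomorphism, and $S_k(\Gamma)=\mathcal P_k$ for all $k$.*

*Proof.* Fix a basis $e_j$ of $V$. Write $x_j=e_j(x)$, $v=\sum v^{(j)}e_j$ and $\|v\|=\max|v^{(j)}|$.

**Step 1: the Bezoutian.** For $x,y\in\Psi$ put
$$a_{ij}(x,y)=\sum_v\frac{c_i(v)\,v^{(j)}}{v(x)\,v(y)},\qquad b(x,y)=\det\big(a_{ij}(x,y)\big).$$
The terms are $O(\|v\|^{-1})$, so these series converge. We have
$$\sum_j a_{ij}(x,y)(y_j-x_j)=f_i(x)-f_i(y),\qquad a_{ij}(x,x)=-\frac{\partial f_i}{\partial x_j}(x).$$
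Put $J=\det(-\partial f_i/\partial x_j)$. Then
$$b(x,x)=J(x),\qquad b(x,y)=0\ \text{ if }f(x)=f(y)\text{ and }x\ne y.\tag{3.1}$$

**Step 2: averaging.** Put $c(\mathbf v)=\prod c_i(v_i)$. Expanding the determinant by multilinearity in its rows gives
$$B(x,y):=\sum_{\gamma\in\Gamma}b(x,y\circ\gamma)=\sum_{\mathbf v,\gamma}\frac{c(\mathbf v)\det\mathbf v}{\prod_i v_i(x)\,\prod_i(\gamma v_i)(y)},$$
where $\mathbf v$ runs through the bases of $V$ contained in a fixed $\Gamma$-stable lattice.

To prove convergence, put $N(\mathbf v)=\prod\|v_i\|$. Since $\det\mathbf v=\det\gamma\mathbf v$, we have $|\det\mathbf v|\le\min(N(\mathbf v),N(\gamma\mathbf v))$. For fixed $x,y$, the term indexed by $(\mathbf v,\gamma)$ is therefore
$$O\big(1/\max(N(\mathbf v),N(\gamma\mathbf v))\big).$$
Only finitely many lattice tuples have $N$ below a given bound, and the pair $(\mathbf v,\gamma\mathbf v)$ determines $\gamma$. So the terms tend to zero, and the series may be rearranged freely.

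Grouping by orbits gives
$$B(x,y)=\sum_{\mathbf v\bmod\Gamma}c(\mathbf v)\det(\mathbf v)\,P_{\mathbf v}(x)P_{\mathbf v}(y).$$
Thus $B$ lies in the finite-dimensional space $\mathcal P_r\otimes\mathcal P_r$. Write it as a finite sum $B(x,y)=\sum_\alpha G_\alpha(x)H_\alpha(y)$ with $G_\alpha,H_\alpha\in\mathcal P_r$.

By (3.1) and the freeness of the action, whenever $f(x)=f(y)$ we have
$$B(x,y)=\begin{cases}J(x)&\text{if }y\in\Gamma x,\\0&\text{otherwise.}\end{cases}\tag{3.2}$$
In particular $J=\sum G_\alpha H_\alpha$ is a nonzero cusp form of weight $2r$.

**Step 3: the trace pairing.** The finite map $f:Z\to\mathbb A^r$ is separable because $J\neq0$. For cusp forms $F,G$ put
$$\langle F,G\rangle=\operatorname{Tr}_{C(Z)/C(f)}(FG/J).$$
We claim that this is a polynomial in $f$.

The rational differential form $(FG/J)\,df_1\wedge\dots\wedge df_r$ on $Z$ pulls back to $\pm FG\,dx_1\wedge\dots\wedge dx_r$ on $\Psi$. So it is regular on $Z^\circ$. In a chart (F3) it is a constant multiple of
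$$FG\,t^{-2}\,dt\wedge de_2\wedge\dots\wedge de_r .$$
This is regular because $F$ and $G$ are both divisible by $t$.

Hence, outside a closed subset of codimension at least two, $Z$ is smooth and the form is regular. Under a finite separable map of smooth varieties, the trace of a regular top-degree form is regular. So $\langle F,G\rangle$ is regular in codimension one on $\mathbb A^r$, which proves the claim.

The pairing is $C[f]$-bilinear. It takes weights $k$ and $l$ to weight $k+l-2r$.

**Step 4: reproduction.** A general fibre of $f$ consists of $\delta(\Gamma)$ points of $Z^\circ$ at which $J\ne0$, and the trace is the sum over the fibre. For $x$ in such a fibre, (3.2) gives
$$F(x)=\sum_{y\in f^{-1}(f(x))}B(x,y)\frac{F(y)}{J(y)}.$$
Therefore every cusp form satisfies
$$F=\sum_\alpha\langle H_\alpha,F\rangle\,G_\alpha .\tag{3.3}$$
So $\mathcal P_r$ generates $S(\Gamma)$ over $C[f]$. By (2.2), $S_k(\Gamma)=\mathcal P_k$.

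On $S_r(\Gamma)$ the pairing takes values in $C$, and it is nondegenerate by (3.3). Pairing with a dual basis shows that a basis of $S_r(\Gamma)$ is linearly independent over $C[f]$. ∎

**Proof of Theorem A(1).** Let $f$ be any parameter system for a fine group $\Gamma$. Choose a small normal subgroup $\Gamma'$. Then $f$ is also a parameter system for $\Gamma'$.

By Proposition 3.1, $S(\Gamma')$ is a maximal Cohen–Macaulay $M(\Gamma')$-module, and its Hilbert series is a constant times $z^r/(1-z)^r$. It is therefore free over $C[f]$ with a basis in weight $r$. The isomorphism $C[f]\otimes S_r(\Gamma')\to S(\Gamma')$ is $\Gamma$-equivariant, and $\Gamma$ acts trivially on $C[f]$. Take invariants. ∎

The nonzero ideal $S(\Gamma)$ has rank $\delta(\Gamma)$ over $C[f]$. Hence
$$\dim S_k(\Gamma)=\delta(\Gamma)\binom{k-1}{r-1}\qquad(k\ge1).\tag{3.4}$$

## 4. Harmonic cocycles and the Steinberg module

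In this section $\Gamma$ is fine. We identify $\mathcal B$ with the space of norms on $V_\infty$ up to scaling. The stabilizer in $\Gamma$ of a simplex is a finite $p$-group and fixes the simplex pointwise. A simplex is *stable* if its stabilizer is trivial. The other simplices form the subcomplex $\mathcal B^{\rm un}=\bigcup_{\gamma\ne1}\mathcal B^\gamma$. Each fixed set $\mathcal B^\gamma$ is convex.

An ordered basis $\mathbf e$ of $V_\infty$ defines an oriented chamber $\sigma_{\mathbf e}=[L_0,\dots,L_{r-1}]$, where
$$L_i=\langle\pi e_1,\dots,\pi e_i,e_{i+1},\dots,e_r\rangle_{O_\infty}.$$
For a basis $\mathbf v$ of $V$, let $\mathcal A_{\mathbf v}\in\mathrm{Har}(\mathbb Z)$ be the fundamental cycle of its apartment. Its value on $\sigma_{\mathbf e}$ is $\operatorname{sgn}w$ if $e_i=\pi^{n_i}v_{w(i)}$ for a permutation $w$. It vanishes outside the apartment.

Let $\Sigma$ be the full simplex on the vertex set $V\setminus0$, and $\Sigma'$ the subcomplex of finite sets that do not span $V$. By [LS], $\mathrm{St}=H_{r-1}(\Sigma,\Sigma')$. Thus $\mathrm{St}$ is generated by alternating symbols $[v_1,\dots,v_r]$, which vanish on dependent tuples, subject to
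$$\sum_{i=0}^r(-1)^i[v_0,\dots,\widehat{v_i},\dots,v_r]=0.\tag{4.1}$$

**Lemma 4.1.** *There are finitely many $\Gamma$-orbits of stable simplices.*

*Proof.* Let $\Gamma\supset\Gamma(\mathfrak n)$, and let $g$ be the genus of $K$. Gluing $Y$ to an $O_\infty$-lattice $L$ gives a vector bundle $\mathcal E$ on the curve of $K$. The $\mathrm{GL}(Y)$-orbit of the vertex $[L]$ is determined by the class of $\mathcal E$ up to twists by $\mathcal O(\infty)$.

Suppose a nonzero proper subbundle $\mathcal F$ has slopes satisfying
$$\mu(\mathcal F)-\mu(\mathcal E/\mathcal F)>g-1+\deg\mathfrak n+\deg\infty .$$
Riemann–Roch gives a nonzero map $h:\mathcal E/\mathcal F\to\mathcal F(-\mathfrak n-\infty)$. Then $1+h\in\Gamma(\mathfrak n)$ acts trivially on $L/\pi L$, so it fixes every simplex containing $[L]$.

The remaining bundles have bounded differences between their Harder–Narasimhan slopes, so they form finitely many classes up to twist. Since $\mathcal B$ is locally finite, the lemma follows. ∎

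For a subspace $0\ne U\ne V$, a norm $\nu$ and $0<\varepsilon\le1$, define the norm
$$\nu_\varepsilon(v)=\inf_{u\in U_\infty}\max\big(\varepsilon\nu(u),\nu(v-u)\big).$$
Then $\varepsilon\nu\le\nu_\varepsilon\le\nu$, and $\nu_\varepsilon=\varepsilon\nu$ on $U_\infty$. The quotient norm $\bar\nu$ on $V_\infty/U_\infty$ is unchanged. This deformation is continuous and commutes with the stabilizer of $U$.

**Lemma 4.2.** *We have $H_c^*(\mathcal B^{\rm un},\mathbb Z)=0$. Consequently, a harmonic cocycle that vanishes on all stable chambers is zero.*

*Proof.* Let $H\ne1$ be a finite subgroup of $\Gamma$, and put $U=V^H$. As $H$ is a $p$-group, $0\ne U\ne V$, and $H$ fixes a nonzero vector of $V/U$. Lift this vector to $v\in V$, and choose $\gamma\in H$ with $u=(\gamma-1)v\ne0$. Then $u\in U$.

The function $\beta(\nu)=\nu(u)/\bar\nu(v)$ on $\mathcal B$ is continuous and positive. Since $u=(\gamma-1)(v-u')$ for every $u'\in U_\infty$, we have $\beta\le1$ on $\mathcal B^H$. Hence $\beta(\nu_\varepsilon)\le\varepsilon$ for $\nu\in\mathcal B^H$.

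If $\nu_\varepsilon$ stays in a compact set, then $\varepsilon$ is therefore bounded away from zero, and $\nu$ stays in a compact set too. So the map
$$\mathcal B^H\times(0,1]\to\mathcal B^H,\qquad(\nu,\varepsilon)\mapsto\nu_\varepsilon$$
is proper. It is the identity at $\varepsilon=1$. Thus the identity of $H^*_c(\mathcal B^H)$ factors through $H_c^*(\mathcal B^H\times(0,1])=0$, and $H^*_c(\mathcal B^H)=0$.

The $\mathcal B^\gamma$ with $\gamma\neq 1$ form a locally finite cover of $\mathcal B^{\rm un}$ by subcomplexes. Each nonempty intersection is some $\mathcal B^H$ as above. The Mayer–Vietoris spectral sequence for finitely supported cochains gives $H_c^*(\mathcal B^{\rm un})=0$.

Finally, $W$-valued top-dimensional cycles supported on $\mathcal B^{\rm un}$ are the same as homomorphisms $H_c^{r-1}(\mathcal B^{\rm un},\mathbb Z)\to W$. ∎

The next proof follows the method of Quillen and Grayson [Gy]. For $\Gamma(\mathfrak n)$ the homology was computed in [BC], where a description by apartments is stated as an expectation.

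**Lemma 4.3.** *We have $H_i(\mathcal B,\mathcal B^{\rm un})=0$ for $i\ne r-1$. Each $\mathcal A_{\mathbf v}$ contains only finitely many stable chambers, and sending $[\mathbf v]$ to the stable part of $\mathcal A_{\mathbf v}$ is an isomorphism $\mathrm{St}\to H_{r-1}(\mathcal B,\mathcal B^{\rm un})$.*

*Proof.* Let $D\subset\mathcal B^{\rm un}\times\Sigma'$ be the union of the cells $\sigma\times\tau$ such that some $1\ne\gamma\in\Gamma$ fixes $\sigma$ and every vertex of $\tau$.

For fixed $\sigma$, the admissible $\tau$ form a cone. Any nonzero vector fixed by the stabilizer of $\sigma$ is an apex.

For fixed $\tau$ with span $U$, the admissible $\sigma$ form the complex $\mathcal B_U=\bigcup_{1\ne\gamma\in\Gamma^U}\mathcal B^\gamma$. The deformation $\nu\mapsto\nu_\varepsilon$ preserves it. Choose $1\ne\eta\in\Gamma$ such that $\eta-1$ factors through a map $V/U\to U$. For $\nu$ in a compact set and $\varepsilon$ small,
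$$\nu_\varepsilon((\eta-1)v)\le \mathrm{const}\cdot\varepsilon\,\bar\nu(v)\le\nu_\varepsilon(v)\qquad(v\in V_\infty),$$
so $\eta$ fixes $\nu_\varepsilon$. Every compact subset of $\mathcal B_U$ thus deforms inside $\mathcal B_U$ into the nonempty convex set $\mathcal B^\eta$. Hence $\mathcal B_U$ is acyclic.

The two spectral sequences of the cellular double complex of $D$ now show that both projections of $D$ are homology isomorphisms. Since $\mathcal B$ and $\Sigma$ are contractible,
$$H_i(\mathcal B,\mathcal B^{\rm un})\cong\widetilde H_{i-1}(D)\cong H_i(\Sigma,\Sigma').$$
The right side has no chains in degrees below $r-1$, and the left side has none in degrees above $r-1$.

It remains to find the image of $[\mathbf v]$. The apartment of $\mathbf v$ consists of the norms
$$\nu^a\Big(\sum\lambda_iv_i\Big)=\max|\lambda_i|q^{-a_i},\qquad a\in\mathbb R^r/\mathbb R(1,\dots,1).$$
For $i\ne j$ choose a nontrivial transvection $\gamma_{ij}\in\Gamma$ that adds a multiple of $v_i$ to $v_j$ and fixes the other basis vectors. There is $c>0$ such that $\gamma_{ij}$ fixes $\nu^a$ whenever $a_i-a_j\ge c$.

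Let $z$ denote barycentric coordinates on the simplex $\mathbf v$ of $\Sigma$. For $R\ge rc$ put $\varphi_R(z)=\nu^{Rz}$. If $z_j=0$, then $z_i\ge1/r$ for some $i$. The element $\gamma_{ij}$ then fixes both $\varphi_R(z)$ and the vertices of the face $z_j=0$. So $z\mapsto(\varphi_R(z),z)$ lifts the boundary of the simplex to $D$. Hence $[\mathbf v]$ corresponds to the relative class of the affine simplex $\varphi_R$.

Every point of the apartment outside this affine simplex lies on the boundary of some $\varphi_{R'}$ with $R'>R$, and so is unstable. The class of $\varphi_R$ is therefore the stable part of $\mathcal A_{\mathbf v}$, up to a sign depending only on $r$. ∎

Let $\mathcal C_i$ be the simplicial chain groups of $(\mathcal B,\mathcal B^{\rm un})$. By Lemma 4.1 they are free $\mathbb Z[\Gamma]$-modules of finite rank. By Lemma 4.3 the sequence
$$0\to\mathrm{St}\to\mathcal C_{r-1}\to\dots\to\mathcal C_0\to0\tag{4.2}$$
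is exact, and hence split exact over $\mathbb Z[\Gamma]$.

**Proposition 4.4.** *For every $C[\Gamma]$-module $W$, the map*
$$\Theta:(\mathrm{St}\otimes W)_\Gamma\to\mathrm{Har}(W)^\Gamma,\qquad[\mathbf v]\otimes w\mapsto\sum_{\gamma\in\Gamma}\mathcal A_{\gamma\mathbf v}\cdot\gamma w$$
*is an isomorphism.*

*Proof.* The $\mathcal A_{\mathbf v}$ satisfy the relations of $\mathrm{St}$ by Lemmas 4.2 and 4.3. The sum is locally finite. Indeed, if a given norm $\nu$ lies in the apartment of $\gamma\mathbf v$, then that basis is $\nu$-orthogonal. So $\prod\nu(\gamma v_i)$ is determined by $\det\gamma\mathbf v=\det\mathbf v$, which leaves finitely many $\gamma$.

Summation over $\Gamma$ identifies $(\mathcal C_i\otimes W)_\Gamma$ with the equivariant alternating $W$-valued functions on oriented stable $i$-simplices. Every chamber containing a stable face is stable. So restriction to stable chambers defines a map
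$$\rho:\mathrm{Har}(W)^\Gamma\to\ker\big((\mathcal C_{r-1}\otimes W)_\Gamma\to(\mathcal C_{r-2}\otimes W)_\Gamma\big)=(\mathrm{St}\otimes W)_\Gamma ,$$
where the equality uses the splitting of (4.2). By Lemma 4.3, $\rho\Theta$ is the identity. By Lemma 4.2, $\rho$ is injective. ∎

## 5. The residue isomorphism

For an ordered basis $\mathbf e$ of $V_\infty$, the part of $\Psi$ above the open chamber $\sigma_{\mathbf e}$ is the polyannulus
$$|e_1|>|e_2|>\dots>|e_r|>|\pi e_1|.$$
Put $\operatorname{dlog}\mathbf e=\bigwedge_i de_i/e_i$. For a holomorphic $r$-form $\omega$, let $\operatorname{res}_{\mathbf e}\omega$ be the coefficient of $\operatorname{dlog}\mathbf e$ in its Laurent expansion on this polyannulus.

We view $\bigwedge^rV$ as a space of constant $r$-forms, and write $d\mathbf v=v_1\wedge\dots\wedge v_r$. For a form $F$ of weight $k\geq r$ define
$$\operatorname{Res}(F)(\sigma_{\mathbf e})=\big(Q\otimes\eta\mapsto\operatorname{res}_{\mathbf e}(FQ\eta)\big)\in W_k .$$
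For $r=2$ this is Teitelbaum's map in homogeneous coordinates. The proof below shows in particular that, for cusp forms, it depends only on the oriented chamber and is harmonic. It commutes with $\mathrm{GL}(V)$ by construction, and hence with Hecke operators.

**Lemma 5.1.** *Let $\mathbf v$ be a basis of $V$ and $n\in\mathbb Z^r$. Then $\operatorname{res}_{\mathbf e}(\mathbf v^n\operatorname{dlog}\mathbf v)$ equals $\mathcal A_{\mathbf v}(\sigma_{\mathbf e})$ if $n=0$, and is zero otherwise.*

*Proof.* On the polyannulus, the expression of $v_i$ in the basis $\mathbf e$ has a single dominant term. So
$$v_i=a_ie_{j(i)}(1+h_i),\qquad h_i=\sum_{j\ne j(i)}b_{ij}\,e_j/e_{j(i)},$$
where every term of $h_i$ has absolute value less than one.

Up to a constant factor, the Laurent expansion of the form is the specialization of an expansion with coefficients in $\mathbb Z[e_1^{\pm1},\dots,e_r^{\pm1}][[b_{ij}]]$. We may therefore compute its residue over $\mathbb Q$, with the $b_{ij}$ as indeterminates. Exact forms have residue zero.

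If $n_i\ne0$, the form is $\pm n_i^{-1}d\big(\mathbf v^n\bigwedge_{l\ne i}dv_l/v_l\big)$, so its residue vanishes.

If $n=0$, use $dv_i/v_i=de_{j(i)}/e_{j(i)}+d\log(1+h_i)$. The form then differs from $\bigwedge_i de_{j(i)}/e_{j(i)}$ by an exact form. Its residue is the sign of $i\mapsto j(i)$ if this map is a permutation, and zero otherwise.

Finally, $j(i)=j$ means that a multiple of $v_i$ generates $L_{j-1}/L_j$. So the map is a permutation exactly when $\sigma_{\mathbf e}$ lies in the apartment of $\mathbf v$, and its sign is then $\mathcal A_{\mathbf v}(\sigma_{\mathbf e})$. ∎

**Proof of Theorem B.** For $w\in W_k$ define the rational function
$$\kappa([\mathbf v]\otimes w)=\sum_{\alpha\ge0,\ |\alpha|=k-r}\frac{w(\mathbf v^\alpha\otimes d\mathbf v)}{v_1^{\alpha_1+1}\cdots v_r^{\alpha_r+1}}.$$

We check that $\kappa$ is well defined on $\mathrm{St}\otimes W_k$. Fix a determinant on $V$. The functionals $w_\xi(Q\otimes d\mathbf v)=Q(\xi)\det\mathbf v$, for $\xi\in\operatorname{Hom}_K(V,C)$, span $W_k$. For $w=w_\xi$, the displayed function is the part of degree $k-r$ in $\xi$ of
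$$\det\mathbf v\Big/\prod_iv_i(x-\xi).$$
This expression is alternating, vanishes on dependent tuples, and satisfies (4.1) by Cramer's rule.

The map $\kappa$ is $\mathrm{GL}(V)$-equivariant. For fine $\Gamma$ we obtain
$$\Pi:(\mathrm{St}\otimes W_k)_\Gamma\to S_k(\Gamma),\qquad z\mapsto\sum_{\gamma\in\Gamma}\gamma\kappa(z).$$
Its image is $\mathcal P_k$, by (2.1) and Lemma 2.3.

Evaluating on the basis $\mathbf v^\beta\otimes d\mathbf v$ and applying Lemma 5.1 gives $\operatorname{Res}\kappa([\mathbf v]\otimes w)=\mathcal A_{\mathbf v}\cdot w$. Poincaré series converge uniformly on affinoids, so their residues may be computed termwise. Therefore
$$\operatorname{Res}\circ\,\Pi=\Theta.\tag{5.1}$$

Suppose first that $\Gamma$ is small. Then $\Pi$ is surjective by Proposition 3.1, so (5.1) shows that $\operatorname{Res}$ is a well-defined map $S_k(\Gamma)\to\mathrm{Har}(W_k)^\Gamma$. Since $\Theta$ is bijective, so are $\Pi$ and $\operatorname{Res}$.

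For general $\Gamma$, choose a small normal subgroup by Lemma 2.2. Twist its residue isomorphism by $\det^m$ and take $\Gamma$-invariants. This proves the first assertion. If $\Gamma$ is fine, then $\operatorname{Res}$ and $\Theta$ are now both bijective, so $\Pi$ is bijective by (5.1). ∎

In particular, $S_k(\Gamma)=\mathcal P_k$ for every fine $\Gamma$.

**Proof of Theorem A(4).** We may assume $k\ge r$. Take (4.2) for $\Gamma'$, tensor with $W_k$, and take $\Gamma$-coinvariants. The sequence remains split exact. Its first term is $S_k(\Gamma)$, and its other terms are free of finite rank over $C[\Gamma'/\Gamma]$. So $S_k(\Gamma)$ is stably free, and hence free by the Krull–Schmidt theorem. ∎

## 6. The boundary and the degree

Let $\Gamma$ be fine. Let $I_s$ be the ideal of forms of positive weight that vanish on every $\Psi_U$ with $\dim U<s$. Thus $I_1=M_{>0}(\Gamma)$, $I_r=S(\Gamma)$ and $I_{r+1}=0$.

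**Proposition 6.1.** *Restriction is an isomorphism*
$$I_s/I_{s+1}\xrightarrow{\ \sim\ }\bigoplus_{U\bmod\Gamma,\ \dim U=s}S(\Gamma_U).$$
*Let $R\subset M(\Gamma)$ be a subalgebra generated by forms of weight one without a common zero on $X_\Gamma$. Then $I_s/I_{s+1}$ is generated over $R$ by the $P_{\mathbf v}$ with $\mathbf v$ a linearly independent $s$-tuple.*

*Proof.* The map is injective by definition. If $\mathbf v$ spans $U$, then $P_{\mathbf v}\in I_s$ maps to the corresponding Poincaré series in the summand of $U$, and to zero in the other summands. These series span $S(\Gamma_U)$, by Theorem B if $s\ge2$ and trivially if $s=1$. This proves surjectivity.

Now take $s$ general elements of $R_1$. They restrict to a parameter system for each of the finitely many $\Gamma_U$. By Theorem A(1), the direct sum is generated over these elements by its part of weight $s$. ∎

**Proposition 6.2.** *We have $\delta(\Gamma)=d(\Gamma)$.*

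*Proof.* Put $G=\mathrm{GL}(Y)$. The ratio $\lambda(Y)=\delta(\Gamma)/[G:\Gamma]$ does not depend on the fine group $\Gamma$, so take $\Gamma=\Gamma(\mathfrak n)$. In rank one the ratio is $1/(q-1)$.

The boundary divisors $D_U$ of $X_\Gamma$ correspond to the $\Gamma$-orbits of hyperplanes. By Proposition 6.1, the homogeneous coordinate ring of $D_U$ lies between $S(\Gamma_U)$ and $M(\Gamma_U)$. So $D_U$ has degree $\delta(\Gamma_U)$. Intersecting the divisor of $\Delta_a$ with $\mathcal L^{r-2}$ gives
$$(|a|^r-1)\,\delta(\Gamma)=\sum_{U\bmod\Gamma}\operatorname{ord}_{D_U}(\Delta_a)\,\delta(\Gamma_U).\tag{6.1}$$

The $G$-orbits of hyperplanes correspond to ideal classes, through $Y/Y_U\cong\mathfrak a$. The stabilizer of $U$ in $G$ is $\mathfrak a^{-1}Y_U\rtimes(\mathbb F_q^\times\times\mathrm{GL}(Y_U))$. Hence the $G$-orbit of $U$ splits into
$$\frac{[G:\Gamma]}{(q-1)\,|\mathfrak n|^{r-1}\,[\mathrm{GL}(Y_U):\Gamma_U]}$$
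orbits of $\Gamma$. Substituting this and (F4) into (6.1) gives
$$\lambda(Y)=-\sum_{(\mathfrak a)\in\operatorname{Pic}A}\zeta_{(\mathfrak a^{-1})}(1-r)\,\lambda(Y_U).$$
By induction on $r$, we get $\lambda(Y)=(q-1)^{-1}\prod_{i=1}^{r-1}(-\zeta_A(-i))$. This number is positive, and $[G:\mathrm{SL}(Y)]=q-1$. ∎

**Proof of Theorem A(2) and (3).** The dimension formulas follow from (3.4) and Propositions 6.1 and 6.2. Proposition 6.1 also gives generation in weights at most $r$.

The ideals $I_s$ induce a filtration of $\mathcal L^k$. By Proposition 6.1 and Theorem A(1), its $s$-th graded piece has the cohomology of a sum of copies of $\mathcal O_{\mathbb P^{s-1}}(k-s)$. These sheaves have no higher cohomology when $k\ge1$. ∎

## 7. The Eisenstein ring

Gekeler's ring $\mathbf{Eis}(\mathfrak n)$ is generated by the series $\sum_{0\ne v\in u+Y}v^{-k}$ with $u\in\mathfrak n^{-1}Y$ and $k\ge1$ [G7, §2].

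**Proof of Theorem C(1).** Let $A=\mathbb F_q[T]$ and $\Gamma=\Gamma(\mathfrak n)$. After rescaling by a generator of $\mathfrak n$, the Eisenstein series of weight one with $u\notin Y$ are
$$E_y=\sum_{w\in y+\mathfrak nY}\frac1w\qquad(y\in Y\setminus\mathfrak nY).$$
Let $R$ be the algebra they generate. They have no common zero, because $E_y$ has no zero on $\Psi_U$ when $y\in Y_U$. By Proposition 6.1 and descending induction on $s$, it suffices to prove that $P_{\mathbf w}\in R$ for every independent $s$-tuple $\mathbf w$ in $Y$.

Call an $s$-tuple a *frame* if it is a basis of a direct summand of $Y$.

*(a) Frames that are congruent modulo $\mathfrak n$ are $\Gamma$-equivalent.* This is clear for $s=r$. For $s<r$, choose $g\in\mathrm{SL}(Y)$ carrying the first frame to the second. Modulo $\mathfrak n$, it fixes the first frame. The stabilizer $A^{s(r-s)}\rtimes\mathrm{SL}_{r-s}(A)$ of that frame surjects onto its stabilizer in $\mathrm{SL}(Y/\mathfrak nY)$. So $g$ can be corrected to lie in $\Gamma$.

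There are therefore only finitely many series $P_{\mathbf v}$ with $\mathbf v$ a frame. Let $N$ be the $O_\infty$-module they span in $M_s(\Gamma)$. It is compact.

*(b) If $\mathbf w$ is an independent tuple in $Y$ that is not a frame, then $P_{\mathbf w}\in\pi N$.* We use the reduction of Ash and Rudolph [AR]. Let $U$ be the span of $\mathbf w$, and choose $y\in Y_U\setminus\sum Aw_i$. After subtracting an element of $\sum Aw_i$, we have $y=\sum a_iw_i$ with all $|a_i|<1$. Then
$$\frac1{w_1\cdots w_s}=\sum_i\frac{a_i}{y\prod_{j\ne i}w_j}.$$
For $a_i\ne0$, replacing $w_i$ by $y$ multiplies the index in $Y_U$ by $|a_i|$. Now use (2.1) and induction on this index.

Let $\mathbf v$ be a frame. Every tuple congruent to $\mathbf v$ is independent, as one sees by reducing modulo a prime factor of $\mathfrak n$. By (a), the frames among these tuples form a single orbit. By (b), and because $\pi N$ is closed,
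$$E_{v_1}\cdots E_{v_s}=\sum_{\substack{\mathbf w\bmod\Gamma\\ \mathbf w\equiv\mathbf v\ (\mathfrak n)}}P_{\mathbf w}\ \in\ P_{\mathbf v}+\pi N .$$
By Nakayama's lemma these products generate $N$. Hence $N\subset R$, and by (b) all the required $P_{\mathbf w}$ lie in $R$. ∎

**Proof of Theorem C(2).** The reduction in (b), applied with the relation (4.1), shows that the symbols of bases of $A^r$ generate $\mathrm{St}$. So the natural map $\operatorname{Ind}_{\mathrm{GL}_r(\mathbb F_q)}^{\mathrm{GL}_r(A)}\mathrm{St}_q\to\mathrm{St}$ is surjective. Tensor with $W_k$ and take $\Gamma(\mathfrak n)$-coinvariants. By Theorem B, this gives an equivariant surjection from the asserted induced module onto $S_k(\Gamma(\mathfrak n))$.

The module $\mathrm{St}_q$ has rank $q^{r(r-1)/2}$, and $\zeta_A(-i)=1/(1-q^{i+1})$. So both sides have dimension
$$\frac{[\mathrm{GL}_r(A):\Gamma(\mathfrak n)]}{\prod_{i=1}^r(q^i-1)}\binom{k-1}{r-1},$$
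and the surjection is an isomorphism. ∎

Mackey's formula now describes the cusp forms of every congruence subgroup $\Gamma\subset\mathrm{GL}_r(\mathbb F_q[T])$, fine or not:
$$S_{k,m}(\Gamma)\cong\bigoplus_{g\in\Gamma\backslash\mathrm{GL}_r(A)/\mathrm{GL}_r(\mathbb F_q)}\big(\mathrm{St}_q\otimes W_k\otimes{\det}^m\big)^{\mathrm{GL}_r(\mathbb F_q)\cap g^{-1}\Gamma g}.$$

**Proof of Theorem C(3).** Choose a decomposition $Y=\mathfrak ae_1\oplus Y_U$ with $\mathfrak n^{-1}\mathfrak a$ not principal. In the chart (F3) for $\Gamma(\mathfrak n)$ we have $\Lambda=\mathfrak n\mathfrak a^{-1}Y_U$.

Let $v=ae_1+v'\in\mathfrak n^{-1}Y$ with $a\ne0$ and $v'\in U$. The integral ideal $a\mathfrak n\mathfrak a^{-1}$ is not principal, so $[Y_U:a\Lambda]\ge2$. The function $\exp_{Y_U(x)}(v(x))$ is a polynomial of degree $[Y_U:a\Lambda]$ in $\exp_{a\Lambda(x)}(ae_1(x))=a/t$. Its coefficients are holomorphic on $\Psi_U$, and its leading coefficient has no zero. Hence
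$$\sum_{y\in Y_U}(v+y)^{-1}=O(t^2).$$
The sums $\sum_{y\in Y_U}(v+y)^{-k}$ are polynomials without constant term in this sum (the Goss polynomials), so they are also $O(t^2)$.

By uniform convergence, Laurent coefficients in $t$ may be summed over the cosets of $Y_U$. Thus each generator of $\mathbf{Eis}(\mathfrak n)$ equals its restriction to $\Psi_U$ plus $O(t^2)$. The differential of
$$X_{\Gamma(\mathfrak n)}\to\operatorname{Proj}\mathbf{Eis}(\mathfrak n)$$
therefore kills $\partial/\partial t$ along this boundary stratum, so the map is not an isomorphism. It is the normalization map [G7, §5], so its target is not normal. ∎

*Remark.* Theorem C(3) contradicts Corollary 7.17 in the November 2023 version of [G7], which asserts that the Eisenstein compactification is smooth along its boundary divisors. That assertion holds for the normalization, by (F3). The computation of $t$-expansions quoted in (F4) is unaffected.
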